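# Uniqueness and analyticity for the three-dimensional hard-rod gas up to Onsager's transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study hard spherocylinders in $\mathbb R^3$ with continuous positions and orientations, in infinite volume and at large but fixed aspect ratio. Wherever the Onsager functional has a unique non-degenerate minimiser, we prove that the gas has a unique Gibbs measure, an analytic pressure and a correlation length at most of the order of one rod length. Without an external field this covers every activity below Onsager's coexistence value, which is about six hundred times the reach of the spectral method. The bound on the correlation length fails at every larger activity. The result also applies to nematic states held by arbitrarily weak fields, and excludes positional order in them. Finally, we show that the structure factor of the gas converges to the inverse Hessian of the functional. The main tools are an entropy identity for rods revealed in random order, a Bochner identity and a block dynamics which repairs arbitrary boundary conditions.

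**Keywords** Isotropic–nematic phase transition · Onsager functional · Hard rods · Gibbs measures · Decay of correlations · Structure factor

## 1 Introduction

Onsager [18] argued in 1949 that excluded volume alone makes long rods align. He replaced the gas of rods by a functional of their distribution of orientations. Let $dp$ be the uniform probability measure on $\mathbb S^2$ and let the activity $\zeta\in C(\mathbb S^2)$ be positive. In grand-canonical form the functional is

$$
\Omega_\zeta(f)=\int f\log\frac{f}{e\zeta}\,dp+\frac12\langle f,Uf\rangle,\qquad Uf(p)=\int|p\times q|\,f(q)\,dq,\qquad f\ge0 .
$$

A constant activity $\zeta=z$ means that there is no external field. Minimisers $c$ exist and solve $\zeta=ce^{Uc}$, so the isotropic solution is the constant $c$ with $z=ce^{\pi c/4}$. Let $c_I$ be the largest constant which minimises the corresponding $\Omega_z$, and put $z_I=c_Ie^{\pi c_I/4}$. This is Onsager's coexistence point. Numerically $\pi c_I/8\approx3.29$ [16], so that $z_I\approx6\cdot10^3$.

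The critical points of the functional have been studied by Kayser and Raveché [12], Vollmer [21] and Ball [1]. Vollmer showed that $U$ acts on spherical harmonics of even degree $l$ as multiplication by $-\lambda_l$, where

$$
\lambda_l=\frac{\Gamma(\frac{l+1}2)\Gamma(\frac{l-1}2)}{8\,\Gamma(\frac l2+1)\Gamma(\frac l2+2)} .
$$

She also proved that a uniaxial branch bifurcates transcritically at the concentration $1/\lambda_2=32/\pi$.

Whether this diagram describes actual rods is a separate question, discussed in [19]. Expansions justify the functional at low density [11], and nematic phases have been constructed for particles with finitely many orientations [5, 6, 10]. General criteria exclude a phase transition in a repulsive gas below the threshold of Michelen and Perkins [17], and below the spectral threshold of Göbel, Jenssen, Michelen, Pappik, Perkins and Schiller [9]. For thin rods these thresholds correspond to $z=4e/\pi\approx3.5$ and $z=32/\pi\approx10.2$. They leave open whether the gas undergoes some other transition long before $z_I$. We prove that it does not.

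A rod $x=(r,p)\in\mathbb R^3\times\mathbb S^2$ is the set of points at distance less than $\varepsilon/2$ from the segment $r+[-\frac12,\frac12]p$. We put

$$
N=\frac1{2\varepsilon},\qquad dx=dr\,dp,\qquad W(x,y)=\mathbf 1\{x\text{ and }y\text{ overlap}\}.
$$

A configuration $\omega$ is a set of non-overlapping rods, and $u_\omega(x)=\prod_{y\in\omega}(1-W(x,y))$ indicates that there is room for $x$. For a bounded function $a\geq0$ of bounded support, $\mu_a$ is the Poisson process of intensity $Na\,dx$ conditioned to have no overlaps. Its partition function is

$$
Z(a)=\sum_{n\ge0}\frac{N^n}{n!}\int\prod_i a(x_i)\prod_{i<j}\big(1-W(x_i,x_j)\big)\,dx_1\cdots dx_n .
$$

We identify $V\subset\mathbb R^3$ with $V\times\mathbb S^2$ and measure distances between sets in the maximum norm. A *unit cube* is an integer translate of $[0,1)^3$, and a *region* is a finite union of unit cubes. Given a boundary condition $\xi$, we write $\mu_V^\xi=\mu_a$ with $a=\zeta1_Vu_{\xi\setminus V}$. A Gibbs measure is a point process with these conditional laws. The pressure is the limit of $|V|^{-1}\log Z(\zeta1_V)$ along growing cubes.

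Let $\|\cdot\|_\Delta$ be the total variation distance between the laws of the rods centred in $\Delta$. We are interested in the estimate

$$
\|\mu_V^\xi-\mu_V^{\xi'}\|_\Delta\le N^2|\Delta|\,e^{-m\operatorname{dist}(\Delta,V^c)}\quad\text{for all regions }\Delta\subset V\text{ and all }\xi,\xi'. \tag{1}
$$

**Theorem 1 (The isotropic phase of hard rods).**

(a) *For every $z_1<z_I$ there are $\varepsilon_0,m>0$ such that the following holds for all $\varepsilon<\varepsilon_0$. At every activity $z\in(0,z_1]$ the estimate (1) holds, the Gibbs measure is unique and invariant under rigid motions, and the pressure is analytic in $z$.*

(b) *If $z>z_I$ and $\varepsilon$ is small enough, then (1) fails, even with $m=N^{-1/100}$.*

Part (a) is an instance of a general principle.

**Definition 2.** An activity $\zeta$ is *regular* if $\Omega_\zeta$ has a unique minimiser $c$ and the Hessian $c^{-1}+U$ is positive definite on $L^2(\mathbb S^2)$.

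**Theorem 3 (Absence of phase transitions at regular activities).** *Let $\zeta$ be regular. There are $\varepsilon_0,m>0$ such that, for $\varepsilon<\varepsilon_0$, the estimate (1) holds and the Gibbs measure is unique and translation invariant. Moreover, for every $f\in C(\mathbb S^2)$ the pressure at activity $\zeta e^{sf}$ is analytic in $s$ near $0$.*

Regular activities are dense. Indeed, if $c$ is any minimiser of any $\Omega_\zeta$ and $0<s<1$, then $sc^{1-s}\zeta^s$ is regular with minimiser $sc$ (Lemma 7). This applies in particular to nematic minimisers at $z>z_I$. Hence a suitable arbitrarily weak field turns sufficiently thin rods into a homogeneous nematic fluid, without smectic, columnar or crystalline order.

The functional also determines the fluctuations. For $k\in\mathbb R^3$ let $\sigma_k(p)=\sin(k\cdot p/2)/(k\cdot p/2)$ and $U_k=\sigma_kU\sigma_k$.

**Theorem 4 (The structure factor of hard rods).** *Let $\zeta$ be regular with minimiser $c$, let $f:\mathbb S^2\to\mathbb R$ be bounded and measurable, and let $k\in\mathbb R^3$. Under the Gibbs measure, as $\varepsilon\to0$,*

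$$
\frac1N\,\mathbb E\sum_{(r,p)\in\omega\cap[0,1)^3}f(p)\longrightarrow\int cf\,dp,
$$

$$
\lim_{V\uparrow\mathbb R^3}\frac1{N|V|}\operatorname{Var}\sum_{(r,p)\in\omega\cap V}e^{ik\cdot r}f(p)\longrightarrow\big\langle f,(c^{-1}+U_k)^{-1}f\big\rangle .
$$

This is the random phase approximation of Shimada, Doi and Okano [20]. In the isotropic phase, a normalised harmonic of even degree $l$ therefore has susceptibility $c/(1-c\lambda_l)$. The poles of these expressions for $l\ge2$ are the bifurcation points found in [21].

**Remark 5.** The closest earlier work is [9], and our proof borrows several ideas.

- The Bochner identity of Section 4 comes from [14, 2, 13]. In [9] it yields uniqueness and analyticity when the activity times the Mayer operator is bounded below by a number greater than $-1$; see [4] for a discrete counterpart. We apply it with the *free volume of a typical configuration* in place of the activity. Atypical configurations then violate the condition, and they are the main difficulty.
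- Revealing rods in random order is a point-process version of entropy representations and stochastic localisation [3, 8]. We use it to treat a hard core as a mean field, although the interaction is not weak as it is for Kac potentials [15].
- Section 5 is in the spirit of the finite-size criterion of Dobrushin and Shlosman [7]. The factorised form of the needle kernel in Section 2 appears in [20].

Section 2 treats the functional with spatial dependence, and Section 3 compares it with the gas. In Section 4 we prove decay of correlations for boundary conditions that resemble the bulk. Section 5 removes this restriction and proves Theorems 1(a) and 3. Sections 6 and 7 prove Theorems 4 and 1(b), and Section 8 concludes. Two technical lemmas are proved in the appendices.

## 2 The Onsager functional with spatial dependence

We first put regularity into quantitative form. We then show that it controls spatially varying densities, including those produced by boundary conditions.

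### 2.1 A stability assumption

Let $h(w|\rho)=w\log(w/\rho)-w+\rho$. This function is jointly convex, $h(\rho+v|\rho)$ is non-increasing in $\rho$, and

$$
h(w|\rho)\ge\frac{(w-\rho)^2}{2\max(w,\rho)}. \tag{2}
$$

**Assumption 6.** There are $M\ge1$, $\gamma\in(0,1)$ and a positive $c\in C(\mathbb S^2)$ such that $\zeta=ce^{Uc}\le M$ and, with $\bar c=c+\gamma$,

$$
(1-\gamma)\int h(\bar c+v|\bar c)\,dp+\tfrac12\langle v,Uv\rangle\ge0\qquad\text{whenever }-\bar c\le v\le3M .
$$

**Lemma 7.**

(a) *If $c$ minimises $\Omega_\zeta$ and $0<s<1$, then $sc^{1-s}\zeta^s$ is regular with minimiser $sc$.*

(b) *We have $0<c_I\le32/\pi$. For $z_1<z_I$, all constants $z\in(0,z_1]$ satisfy Assumption 6 with constant $c$ and common $M,\gamma$.*

(c) *Every regular activity satisfies Assumption 6.*

The proof is in Appendix B. We impose Assumption 6 until the end of Section 6, and $\varepsilon$ is always sufficiently small. Constants $C$ depend only on $M$ and $\gamma$. The integers $n$ and the thresholds on $\varepsilon$ may also depend on the modulus of continuity of $c$ and on the parameters in a statement.

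### 2.2 The excluded volume operator

Define

$$
Kf(x)=N\int W(x,y)f(y)\,dy,\qquad Af(r,p)=\int_{-1/2}^{1/2}f(r+sp,p)\,ds,\qquad K_0=AUA .
$$

The operator $K$ is symmetric, preserves positivity and has range less than $2$. For a unit cube $Q$ we write $Q^+$ for the concentric cube of side $5$.

Fix nested $\mathbb Z^3$-periodic partitions of $\mathbb R^3\times\mathbb S^2$ which divide every unit cube into finitely many cells of positive measure, with diameters tending to zero. Let $P_n$ be averaging over the cells of the $n$th partition. Unmarked norms are $L^2$ norms or the associated operator norms.

**Lemma 8.**

(a) *$K1\le1$, and $Kc=Uc+O(\varepsilon)$ uniformly.*

(b) *$\|K-K_0\|\le C\varepsilon$. More precisely, the Fourier symbol $\hat K(k)$ of $K$ is an operator on $\mathbb S^2$ with bounded kernel, and $\|\hat K(k)-U_k\|\le C\varepsilon$.*

(c) *$\lim_{n\to\infty}\limsup_{\varepsilon\to0}\|K(1-P_n)\|=0$.*

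(d) *$\|K^21_\Lambda\|_{HS}^2\le C|\Lambda|$ for every region $\Lambda$.*

This is proved in Appendix A. Part (d) is where we use that thin rods rarely form short cycles of overlaps. We fix $n_0$ such that $|P_{n_0}c-c|\le\gamma/4$ and, for small $\varepsilon$,

$$
2\|K(1-P_{n_0})\|+\|K-K_0\|\le\gamma/(6M).
$$

**Lemma 9.** *Let $0\le\rho\le M$ and $0\le w\le3M$ have bounded support, and suppose that $P_{n_0}\rho\le\bar c$. Then $v=w-\rho$ satisfies*

$$
\int h(w|\rho)+\tfrac12\langle v,Kv\rangle\ge\frac\gamma2\int h(w|\rho)\ge\frac{\gamma}{12M}\|v\|^2 . \tag{3}
$$

*Moreover, for every bounded $g$,*

$$
\int\rho g^2+\langle\rho g,K(\rho g)\rangle\ge\frac\gamma2\int\rho g^2. \tag{4}
$$

*Proof.* Write $P=P_{n_0}$. Jensen's inequality, the monotonicity of $h$ and Jensen's inequality again give

$$
\int h(w|\rho)\ge\int h(Pw|P\rho)\ge\int h(\bar c+Pv|\bar c)\ge\int h(\bar c+APv|\bar c).
$$

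Applying Assumption 6 at each $r$, we obtain $(1-\gamma)\int h(w|\rho)+\frac12\langle Pv,K_0Pv\rangle\ge0$. By the choice of $n_0$ and (2), the difference between $\langle Pv,K_0Pv\rangle$ and $\langle v,Kv\rangle$ is at most $\gamma\int h(w|\rho)$. This proves (3). For (4), take $w=\rho(1+tg)$ and let $t\to0$. ∎

### 2.3 Balanced boundary conditions

From now on $\Lambda$ is a cubic region and $a$ is a *profile*, that is, a function with $0\le a\le M1_\Lambda$. For $w\ge0$ vanishing where $a$ does, put

$$
\mathcal F_a(w)=\int w\log\frac w{ea}+\frac12\langle w,Kw\rangle,\qquad \operatorname{Ex}(w)=\mathcal F_a(w)-\min\mathcal F_a .
$$

The direct method gives a minimiser, and every minimiser solves $\rho=ae^{-K\rho}$. More generally, if $\rho=ae^{-K\rho+\psi}$ and $v=w-\rho$, then

$$
\mathcal F_a(w)-\mathcal F_a(\rho)=\int h(w|\rho)+\tfrac12\langle v,Kv\rangle+\langle v,\psi\rangle . \tag{5}
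$$

Our candidate for the density is $\rho^*=ae^{-K(c1_\Lambda)}$, for which $\psi=K(\rho^*-c1_\Lambda)$. We call $a$ *$n$-balanced* at a unit cube $Q\subset\Lambda$ if

$$
|P_n(\rho^*-c)|\le2/n\quad\text{on }Q .
$$

This condition is convex in $a$ and becomes stronger as $n$ grows. We say that $a$ is *$n$-balanced around* an arbitrary unit cube $Q$ if it is $n$-balanced at all unit cubes of $\Lambda$ within distance $n$ of $Q$.

**Lemma 10.** *For every $\delta>0$ there is an $n$ with the following property. If $a$ is $n$-balanced around $Q$, then for all $0\le w\le3a$ and all unions $S$ of unit cubes,*

$$
\|K(1_S(\rho^*-c1_\Lambda))\|_{L^2(Q)}\le\delta,\qquad \|w-\rho^*\|^2_{L^2(Q)}\le C\operatorname{Ex}(w)+\delta .
$$

*Proof.* Split $f=1_S(\rho^*-c1_\Lambda)$ into $P_nf$ and $(1-P_n)f$. Lemma 8(c) gives $\|Kf\|_{L^2(Q')}\le\eta$ for all unit cubes $Q'$ within distance $n-3$ of $Q$, where $\eta$ is as small as we like for large $n$. This proves the first claim and also bounds $\psi$. In the same cubes $P_{n_0}\rho^*\le\bar c$.

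Let $B_j$ be the cube of side $2j+1$ concentric with $Q$, where $2\le j\le n-3$. Put $v=w-\rho^*$, $v_j=v1_{B_j}$ and $E_j=\|v1_{B_j}\|^2$. By (5) and (3),

$$
\begin{aligned}
\operatorname{Ex}(w)&\ge\mathcal F_a(w)-\mathcal F_a(w-v_j)\\
&=\int_{B_j}h(w|\rho^*)+\tfrac12\langle v_j,Kv_j\rangle+\langle v_j,\psi\rangle+\langle v_j,K(v-v_j)\rangle\\
&\ge\frac{\gamma}{12M}E_j-C\eta j^{3/2}E_j^{1/2}-(E_{j+2}-E_{j-2}).
\end{aligned}
$$

Hence $E_{j-2}\le C\big(E_{j+2}-E_{j-2}+\operatorname{Ex}(w)+\eta^2j^3\big)$. With $\vartheta=C/(1+C)<1$ this yields

$$
E_{j-2}\le\vartheta E_{j+2}+\operatorname{Ex}(w)+\eta^2j^3 .
$$

Iteration and the bound $E_j\le Cj^3$ give $E_0\le C(\operatorname{Ex}(w)+\eta^2+n^3\vartheta^{n/4})$. ∎

Suppose that $a$ is $n$-balanced throughout $\Lambda$, with $n$ large. Applying Lemma 10 to a minimiser $\rho$ shows that $P_{n_0}\rho\le\bar c$. Thus (5) and (3) imply

$$
\|w-\rho\|^2\le C\operatorname{Ex}(w)\qquad\text{for }0\le w\le3a. \tag{6}
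$$

## 3 Comparison of the gas with the functional

We compare $\mu_a$ with a process in which rods are deposited one at a time. Sections 3.1 and 3.2 use only Lemma 8 and the bound $a\le M$.

Write $D_xF(\omega)=F(\omega+x)-F(\omega)$ and $\tau=N^{-1/5}$. We will use the Georgii–Nguyen–Zessin (GNZ) equation for $\mu_a$, which is immediate from the definition:

$$
\mathbb E\sum_{x\in\omega}G(x,\omega-x)=N\,\mathbb E\int a(x)u_\omega(x)G(x,\omega)\,dx .
$$

### 3.1 A reference process

Given $0\le\rho\le M1_\Lambda$, let $(\omega'_t)_{0\le t\le1}$ start empty and add rods at rate $Nq_t(x)\,dx$, where

$$
q_t=\rho\,e^{tK\rho}\,u_{\omega'_t}.
$$

**Lemma 11.** *For $t\le1$, every function $|g|\le1$ and every Borel set $S$,*

$$
\mathbb E\|K(g(q_t-\rho))\|^2\le\frac{C|\Lambda|}N,\qquad \big\|\mathbb Eu_{\omega_t'\cap S}-e^{-tK(\rho1_S)}\big\|^2\le\frac{C|\Lambda|}N .
$$

*If $\rho$ minimises $\mathcal F_a$, then*

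$$
-N^{-1}\log Z(a)\le\min\mathcal F_a+C|\Lambda|N^{-1/2}. \tag{7}
$$

*Proof.* We have

$$
q_t-\rho=-\int_0^tq_sK(q_s-\rho)\,ds-\mathcal M_t,
$$

where $\mathcal M$ is the compensated sum of the jumps $q_{s-}W(\cdot,y)$. By the martingale isometry and Lemma 8(d),

$$
\mathbb E\|K(g\mathcal M_t)\|^2\le CN\int_\Lambda\|KW(\cdot,y)\|^2dy=\frac CN\|K^21_\Lambda\|_{HS}^2\le\frac{C|\Lambda|}N .
$$

Gronwall's lemma gives the first claim for $g=1$. The displayed equation then gives it for all $g$.

The bounded process $Y_t=u_{\omega'_t\cap S}e^{tK(\rho1_S)}$ satisfies $\frac d{dt}\mathbb EY_t=-\mathbb E[Y_tK(1_S(q_t-\rho))]$. This proves the second claim. In particular, $\|\mathbb Eq_t-\rho\|^2\le C|\Lambda|/N$.

For (7), compare $\omega'$ with Poisson arrivals at rate $Na$. The relative entropy equals $N\int_0^1\mathbb E\int h(q_t|a)\,dt$. The process $\omega'$ has no overlaps, and this event has Poisson probability $Z(a)e^{-N\int a}$. Therefore

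$$
-\frac1N\log Z(a)\le\int_0^1\!\!\int\mathbb Eq_t\,\Big(\log\frac\rho{ea}+tK\rho\Big)\,dx\,dt .
$$

The bracket equals $-1-(1-t)K\rho$ and is bounded. Replacing $\mathbb Eq_t$ by $\rho$ proves (7). ∎

### 3.2 Revealing the rods in random order

Let $\varphi$ be either $1$ or $e^{-\operatorname{dist}(\cdot,Q^+)}$ for a unit cube $Q$. In both cases $K\varphi\le e^2\varphi$.

**Proposition 12.** *Let $\Phi$ be measurable with $|D_x\Phi|\le\varphi(x)$. For $|\theta|\le1$ let $\nu$ be the probability measure proportional to $e^{\theta\Phi}\mu_a$. There is a random function $0\le w\le3a$ such that*

$$
\mathbb E\operatorname{Ex}(w)\le C|\Lambda|(\tau+|\theta|) \tag{8}
$$

*and such that, for the reference process of any $0\le\rho\le M1_\Lambda$,*

$$
|\nu(\Phi)-\mathbb E\Phi(\omega'_1)|\le CN\Big(|\Lambda|(\tau+|\theta|)^{1/2}+\mathbb E\int\varphi\,|w-\rho|\Big). \tag{9}
$$

*For $\theta=0$, the function $w$ is a conditional expectation of $au_\omega$ under $\mu_a$.*

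*Proof.* **Step A: The intensity of revealed rods.** Sample $\omega$ from $\nu$ and give its rods $x_i$ independent uniform times $t_i\in[0,1]$. Let $\omega_t$ consist of the rods with $t_i\le t$, and let $\mathcal G_t$ be the natural filtration.

Put $j(\omega)=e^{\theta\Phi(\omega)}\prod_{x\in\omega}Na(x)$ if there are no overlaps, and $j=0$ otherwise. Define

$$
J_t(\xi)=\sum_{n\ge0}\frac{(1-t)^n}{n!}\int j(\xi+y_1+\dots+y_n)\,dy_1\cdots dy_n .
$$

Given $\mathcal G_t$, the remaining rods $\eta$ have density proportional to $(1-t)^{|\eta|}j(\omega_t\cup\eta)$. Hence $\omega_t$ is a birth process with rate

$$
Nw_t(x)=\frac{J_t(\omega_t+x)}{J_t(\omega_t)}=N\,\mathbb E\big[a(x)u_\omega(x)e^{\theta D_x\Phi(\omega)}\,\big|\,\mathcal G_t\big].
$$

In particular $w_t(x)$ is a martingale, and $w_t\le3au_{\omega_t}$. We take $w=w_\tau$.

Since $\partial_tJ_t(\xi)=-\int J_t(\xi+x)\,dx$, following $\log J_t(\omega_t)$ from $t=0$ to $t=1$ gives

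$$
\log j(\omega)-\log J_0(\emptyset)=\sum_i\log\big(Nw_{t_i-}(x_i)\big)-N\int_0^1\!\!\int w_t .
$$

Let $I(t)=\mathbb E\int w_t\log(w_t/ea)$. Taking expectations, we find

$$
N\int_0^1I(t)\,dt=\theta\nu(\Phi)-\log\mu_a(e^{\theta\Phi})-\log Z(a).
$$

By Jensen's inequality, the first two terms on the right add up to at most $\theta(\nu(\Phi)-\mu_a(\Phi))\le C|\theta|N|\Lambda|$. With (7) we conclude that

$$
\int_0^1I(t)\,dt\le\min\mathcal F_a+C|\Lambda|(\tau+|\theta|). \tag{10}
$$

**Step B: An entropy identity.** The indicator $u_{\omega_t}(x)$ drops to zero at rate $Kw_t(x)$. Therefore

$$
\tilde w_t=w_\tau\,u_{\omega_t}\exp\int_\tau^tKw_s\,ds,\qquad t\ge\tau,
$$

is a martingale starting at $w_\tau$. Put $\mathcal U(s)=\mathbb E\langle w_s,Kw_s\rangle$. Expanding $h(w_t|\tilde w_t)$ and using both martingale properties, we obtain

$$
I(t)=I(\tau)+\int_\tau^t\mathcal U(s)\,ds+\mathbb E\int h(w_t|\tilde w_t). \tag{11}
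$$

**Step C: The mean field is determined early.** Let $\tau\le t\le1-\tau$ and $g\in L^2$. Consider

$$
Y=\frac1{N\tau}\sum_{t_i\le\tau}g(x_i),\qquad Y'=\frac1{N(1-t)}\sum_{t_i>t}g(x_i).
$$

Given $\omega$, the difference $Y-Y'$ is a sum of independent centred terms. Thus $\mathbb E(Y-Y')^2\le C\|g1_\Lambda\|^2/(N\tau)$.

We have $\mathbb E[Y'|\mathcal G_t]=\langle w_t,g\rangle$. Its best $\mathcal G_\tau$-measurable approximation is $\langle w_\tau,g\rangle$, and $Y$ is another such approximation. Hence

$$
\mathbb E\langle w_t-w_\tau,g\rangle^2\le\mathbb E(Y-Y')^2 .
$$

Summing over the images under $K^2$ of an orthonormal basis gives $\mathbb E\|K^2(w_t-w_\tau)\|^2\le C|\Lambda|/(N\tau)$. Since $\|Kf\|^2\le\|f\|\|K^2f\|$, it follows that

$$
\mathbb E\|K(w_t-w_\tau)\|^2\le C|\Lambda|(N\tau)^{-1/2}=C|\Lambda|\tau^2 . \tag{12}
$$

Consequently $|\mathcal U(t)-\mathcal U(\tau)|\le C|\Lambda|\tau$ for these $t$. At all times $|I|$ and $\mathcal U$ are at most $C|\Lambda|$. We integrate (11) over $t$ and note that $I(\tau)+\frac12\mathcal U(\tau)=\mathbb E\mathcal F_a(w_\tau)$. Comparison with (10) gives

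$$
\mathbb E\operatorname{Ex}(w_\tau)+\int_\tau^1\mathbb E\int h(w_t|\tilde w_t)\,dt\le C|\Lambda|(\tau+|\theta|). \tag{13}
$$

This proves (8).

**Step D: A coupling.** Let $\mathcal R$ denote the bracket in (9). By (13) and (2),

$$
\int_\tau^1\mathbb E\|w_t-\tilde w_t\|_{L^1}\,dt\le C\mathcal R .
$$

The exponents in $\tilde w_t$ and in $\rho e^{tK\rho}$ differ by

$$
\int_\tau^tK(w_s-w_\tau)\,ds+(t-\tau)K(w_\tau-\rho)-\tau K\rho .
$$

Using (12) and $K\varphi\le e^2\varphi$, we obtain

$$
\int_0^1\mathbb E\int\varphi\,|w_t-\rho e^{tK\rho}u_{\omega_t}|\,dt\le C\mathcal R .
$$

Construct $\omega_t$ and $\omega'_t$ by thinning the same Poisson process, and let $d(t)=\mathbb E\sum_{y\in\omega_t\triangle\omega_t'}\varphi(y)$. Then $d(t)=N\int_0^t\mathbb E\int\varphi|w_s-q_s|\,ds$. Moreover,

$$
N\int\varphi\,|u_{\omega_s}-u_{\omega'_s}|\le\sum_{y\in\omega_s\triangle\omega_s'}K\varphi(y).
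$$

Thus $d(t)\le CN\mathcal R+C\int_0^td(s)\,ds$. Gronwall's lemma proves (9), because its left side is at most $d(1)$. ∎

### 3.3 Concentration

**Corollary 13.** *Suppose that $|\Lambda|\le\log^4N$.*

(a) *For every $\delta>0$ there is an $n$ such that, if $a$ is $n$-balanced around $Q$, then for every $|g|\le1_Q$ and every union $S$ of unit cubes,*

$$
\mu_a\Big(\Big|\int g\,\big(u_{\omega\cap S}-e^{-K(c1_{S\cap\Lambda})}\big)\Big|>\delta\Big)\le e^{-N^{0.98}} .
$$

(b) *There is an $n_*$ such that, if $a$ is $n_*$-balanced throughout $\Lambda$, then*

$$
\mu_a\big(P_{n_0}(au_\omega)\le\bar c\text{ everywhere}\big)\ge1-e^{-N^{0.97}} . \tag{14}
$$

*Moreover, let $|D_x\Phi|\le1$, and put $\bar\Phi=\mathbb E\Phi(\omega_1')$ for the reference process of a minimiser of $\mathcal F_a$. Then*

$$
|\mu_a(\Phi)-\bar\Phi|\le N^{0.91},\qquad \mu_a\big(|\Phi-\bar\Phi|>2N^{0.91}\big)\le2e^{-N^{0.7}} . \tag{15}
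$$

*Proof.* The derivative of $\log\mu_a(e^{\theta\Phi})$ in $\theta$ is $\nu(\Phi)$. So if $|\nu(\Phi)-\Phi_0|\le B$ for all $|\theta|\le\theta_0$, Chernoff's bound gives $\mu_a(|\Phi-\Phi_0|>2B)\le2e^{-\theta_0B}$.

For (a), take $\Phi=N\int gu_{\omega\cap S}$, for which $|D_x\Phi|\le1_{Q^+}(x)$. Choose $\varphi=e^{-\operatorname{dist}(\cdot,Q^+)}$, $\rho=\rho^*$ and $\theta_0=N^{-1/100}$. For large $n$, Lemma 10 and (8) make the bracket in (9) as small as we like. By Lemmas 11 and 10, $\mathbb E\Phi(\omega_1')/N$ is as close as we like to $\int ge^{-K(c1_{S\cap\Lambda})}$. We may therefore take $B=\delta N/2$.

To obtain (14), apply (a) with $S=\Lambda$ and with $g$ equal to $a/M$ on one cell of $P_{n_0}$. This shows that $P_{n_0}(au_\omega)$ is close to $P_{n_0}\rho^*$ on that cell, and a union bound completes the argument.

For (15), take $\varphi=1$ and $\theta_0=\tau$. By (6), (8) and (9), we may take $B=N^{0.91}\ge CN|\Lambda|\tau^{1/2}$. ∎

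## 4 Decay of correlations for balanced boundary conditions

In this section $|\Lambda|\le\log^4N$, and all profiles are $n_*$-balanced throughout $\Lambda$. We prove a Poincaré inequality with a very small remainder and convert it into spatial decay.

Consider the birth-and-death generator and its Dirichlet form,

$$
\mathcal LF(\omega)=\sum_{x\in\omega}\big(F(\omega-x)-F(\omega)\big)+N\int au_\omega D_xF\,dx,
$$

$$
\mathcal E(F,G)=N\,\mathbb E\int au_\omega\,D_xF\,D_xG\,dx .
$$

By the GNZ equation, $\mathcal L$ is reversible for $\mu_a$. It is bounded, since a unit cube contains the centres of at most $CN^2$ rods. We write $F_t=e^{t\mathcal L}F$ and $\mathcal E(F)=\mathcal E(F,F)$.

If $u_\omega(x)=1$, subtracting $\mathcal LF(\omega)$ from $\mathcal LF(\omega+x)$ gives

$$
D_x\mathcal LF=\mathcal L^x(D_xF)-D_xF-K(au_\omega DF)(x). \tag{16}
$$

Here $\mathcal L^x$ is the generator for the profile $a(1-W(x,\cdot))$. It is reversible for $\mu_a(\,\cdot\,|\,u_\omega(x)=1)$.

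**Proposition 14.** *If $|F|\le1$, then $\operatorname{Var}F\le\frac2\gamma\mathcal E(F)+e^{-N^{1/3}}$.*

*Proof.* The term $\mathcal L^x$ in (16) makes a non-positive contribution to the derivative of $\mathcal E(F_t)$. With $\rho=au_\omega$ and $g=DF_t$, we therefore have

$$
\frac d{dt}\mathcal E(F_t)\le-2N\,\mathbb E\Big[\int\rho g^2+\langle\rho g,K(\rho g)\rangle\Big]\le-\gamma\,\mathcal E(F_t)+e^{-N^{0.96}} .
$$

The last inequality uses (4) on the event in (14), and $|g|\le2$ on its complement. Since $\frac d{dt}\operatorname{Var}F_t=-2\mathcal E(F_t)$, the function $G=F_N$ satisfies

$$
\operatorname{Var}F\le\operatorname{Var}G+\tfrac2\gamma\mathcal E(F)+e^{-N^{0.95}},\qquad \mathcal E(G)\le e^{-N^{0.95}} .
$$

It remains to exclude that $G$ takes different values on two sets which the dynamics hardly connects.

Let $\beta=e^{-\sqrt N}$ and $k=\lceil4N^{0.91}\rceil$. Let $\mathcal B_0$ be the event that deleting some rod changes $G$ by more than $\beta$. The GNZ equation gives $\mu_a(\mathcal B_0)\le\beta^{-2}\mathcal E(G)$. Let $\mathcal B$ be the event that $\mathcal B_0$ can be reached by deleting at most $k$ rods. The iterated GNZ equation gives

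$$
\mu_a(\mathcal B)\le\sum_{j\le k}\frac{(MN|\Lambda|)^j}{j!}\,\mu_a(\mathcal B_0)\le e^{-N^{0.94}} .
$$

Let $G_0$ be a median of $G$. Choose a compact set $\mathcal A\subset\{G\le G_0\}\setminus\mathcal B$ with $\mu_a(\mathcal A)\ge\frac14$. The function

$$
\Phi(\omega)=\min_{\eta\in\mathcal A}|\omega\triangle\eta|
$$

is lower semicontinuous, satisfies $|D_x\Phi|\le1$ and vanishes on $\mathcal A$. Hence (15) gives $\mu_a(\Phi>k)\le2e^{-N^{0.7}}$.

If $\omega\notin\mathcal B$ and $\Phi(\omega)\le k$, choose a nearest $\eta\in\mathcal A$. Passing from both $\omega$ and $\eta$ to $\omega\cap\eta$ by deletions shows that $G(\omega)\le G_0+k\beta$. The same argument applies to $-G$. Thus $\operatorname{Var}G\le e^{-N^{0.4}}$. ∎

**Proposition 15.** *There is a constant $C_0$ such that, with $R=\lceil C_0\log N\rceil$, the following holds. If two profiles $a_0,a_1$ agree at distances less than $R$ from a region $\Delta\subset\Lambda$, then $\|\mu_{a_0}-\mu_{a_1}\|_\Delta\le N^{-2}$.*

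*Proof.* Let $|F|\le1$ depend only on the rods in $\Delta$. The profiles $a_s=(1-s)a_0+sa_1$ are balanced. Differentiating the defining series gives

$$
\frac d{ds}\mu_{a_s}(F)=N\int(a_1-a_0)(y)\operatorname{Cov}_{\mu_{a_s}}\big(F,u_\omega(y)\big)\,dy . \tag{17}
$$

Fix $s$ and use the dynamics for $a_s$. By Proposition 14, $\operatorname{Var}F_t\le e^{-\gamma t}+e^{-N^{1/3}}$.

Let $\Gamma(t)$ be the supremum of $e^{\operatorname{dist}(x,\Delta)}|D_xF_t(\omega)|$ over all $x,\omega$ with $u_\omega(x)=1$. Duhamel's formula for (16) gives $\Gamma(t)\le2+e^2M\int_0^t\Gamma$, so that $\Gamma(t)\le2e^{e^2Mt}$.

We have $|D_xu_\omega(y)|\le W(x,y)$. Hence, if $\operatorname{dist}(y,\Delta)\ge R$,

$$
\begin{aligned}
|\operatorname{Cov}(F,u_\omega(y))|&\le|\operatorname{Cov}(F_t,u_\omega(y))|+\int_0^t|\mathcal E(F_{t'},u_\omega(y))|\,dt'\\
&\le e^{-\gamma t/2}+e^{-N^{1/4}}+Ce^{e^2Mt-R}.
\end{aligned}
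$$

For $t=R/(2e^2M)$ and large $C_0$ this is at most $N^{-4}$. Inserting it into (17) proves the claim. ∎

## 5 Uniqueness of the Gibbs measure and analyticity of the pressure

An arbitrary boundary condition need not be balanced. We construct a round of eight sweeps of block updates. The first four make any configuration resemble the bulk, and the last four remove the differences between two such configurations.

### 5.1 Repairing a configuration

Call $\xi$ *$n$-good* at a unit cube $Q$ if, for every union $S$ of unit cubes,

$$
\big|P_n\big(c\,u_{\xi\cap S}\,e^{K(c1_S)}-c\big)\big|\le1/n\quad\text{on }Q .
$$

Only $S\cap Q^+$ matters, so this is a finite set of local conditions.

For the profile $a=\zeta1_\Lambda u_{\xi\setminus\Lambda}$, Lemma 8(a) gives

$$
\rho^*=(c+O(\varepsilon))\,u_{\xi\setminus\Lambda}\,e^{K(c1_{\Lambda^c})}\quad\text{on }\Lambda .
$$

Hence $a$ is $n$-balanced at $Q\subset\Lambda$ if $\xi$ is $n$-good at $Q$, and also if $Q^+\subset\Lambda$.

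**Lemma 16.** *For every $n$ there is an $n'\ge2n$ with the following property. Let $|\Lambda|\le\log^4N$. Suppose that, for every unit cube $Q'$ within distance $n'$ of $Q$, either $\xi$ is $n'$-good at $Q'$ or $(Q')^+\subset\Lambda$. After the rods in $\Lambda$ are resampled from $\mu_\Lambda^\xi$, the configuration is $n$-good at $Q$ with probability at least $1-e^{-N^{0.97}}$.*

*Proof.* The profile is $n'$-balanced around $Q$. Fix $S$ and a cell $\mathsf C\subset Q$ of $P_n$. Apply Corollary 13(a) to a constant multiple of

$$
g=1_{\mathsf C}\,c\,u_{\xi\cap(S\setminus\Lambda)}\,e^{K(c1_S)} .
$$

For large $n'$, except with probability $e^{-N^{0.98}}$, the integral $\int gu_{\omega\cap S}$ over the new rods $\omega$ is within $|\mathsf C|/2n$ of

$$
\int_{\mathsf C}c\,u_{\xi\cap(S\setminus\Lambda)}\,e^{K(c1_{S\setminus\Lambda})} .
$$

By hypothesis this is within $|\mathsf C|/n'$ of $\int_{\mathsf C}c$. A union bound over $\mathsf C$ and $S$ finishes the proof. ∎

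### 5.2 A contracting block dynamics

Put $\ell=80R$. A *block* is a translate of $[0,\ell)^3$ by an element of $\ell\mathbb Z^3$. For $j=0,1,2,3$, let $\Sigma_j$ be the set of points with some coordinate in $\ell(\mathbb Z+j/4)$. Each coordinate is within distance less than $10R$ of at most one of these four grids. Therefore

$$
\text{every point is at distance at least }10R\text{ from some }\Sigma_j . \tag{18}
$$

The *sweep* of type $j$ resamples the rods in each of the cubes

$$
\ell\big(\mathbf i+\tfrac j4(1,1,1)\big)+[3,\ell-3)^3,\qquad\mathbf i\in\mathbb Z^3 .
$$

These updates are conditionally independent, and each $Q^+$ meets at most one of the cubes. A *round* consists of sweeps of types $0,1,2,3,0,1,2,3$.

We couple two copies of a round update by update, with independent randomness for different updates. For an update of $\Lambda$, let $\mathcal D$ be the union of the unit cubes $Q\subset\Lambda$ for which the two configurations differ in $Q^+\setminus\Lambda$. We couple the new rods so that they agree with maximal probability on the unit cubes at distance at least $R$ from $\mathcal D$. If $\mathcal D$ is empty, they agree everywhere.

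The outcome of a round in a block depends only on the input and the randomness within distance $16\ell$. If the inputs agree there, so do the outputs in that block.

**Proposition 17.** *For any two initial configurations and any block $B$, the probability that the copies differ in $B$ after one round is at most $N^{-3/2}$.*

*Proof.* Put $n_8=n_*$ and $n_i=n_{i+1}'$ for $i=7,\dots,1$, as in Lemma 16. All assertions about the state after sweep $i$ refer to the $2(8-i)\ell$-neighbourhood of $B$.

We claim that after sweep $i\le4$, both copies are $n_i$-good at every unit cube whose distance from at least one of $\Sigma_0,\dots,\Sigma_{i-1}$ is at least $2iR$. If the grid in question is $\Sigma_{i-1}$, the unit cube lies deep inside an updated cube. Otherwise its surroundings were $n_{i-1}$-good before the sweep. In both cases Lemma 16 applies, or the sweep leaves $Q^+$ untouched.

By (18), both copies are good everywhere after the fourth sweep. By Lemma 16 they remain so. The total probability of an exception is at most $C\ell^3e^{-N^{0.97}}$.

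In the last four sweeps all relevant profiles are therefore $n_*$-balanced. Proposition 15 shows that each of the boundedly many relevant couplings succeeds with probability at least $1-N^{-2}$.

Suppose that all of them succeed. After a sweep of type $j$, every rod on which the copies differ lies within distance $R+5$ of an earlier difference that is within distance $3$ of $\Sigma_j$. After sweep $4+i$, all differences thus lie within distance $2iR$ of each of $\Sigma_0,\dots,\Sigma_{i-1}$. For $i=4$, (18) shows that there are none. ∎

### 5.3 Proof of Theorems 1(a) and 3

By Lemma 7 it suffices to work under Assumption 6.

**Mixing and uniqueness.** Start the two copies from $\mu_V^\xi$ and $\mu_V^{\xi'}$, and perform only the updates of cubes contained in $V$. Both laws are preserved.

Let $\pi_k$ be the largest probability of a difference after $k$ rounds, among blocks at distance at least $20k\ell$ from $V^c$. Locality and Proposition 17 give

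$$
\pi_{k+1}\le35^3N^{-3/2}\pi_k\le\pi_k/N .
$$

A region $\Delta$ meets at most $|\Delta|$ blocks. This proves (1) with $m=\log N/(20\ell)\ge1/C$. The estimate (1) implies that the Gibbs measure exists and is unique. It therefore has all the symmetries of the model.

**Analyticity.** At activity $\zeta e^{sf}$, the kernel of an update $i$ has density

$$
1+g_i=\frac{e^{s\sum f(p)}}{\mu_\Lambda^\xi\big(e^{s\sum f(p)}\big)}
$$

with respect to the kernel at $s=0$, the sum running over the new rods. Their number is bounded. Hence, for complex $s$ in a disc $|s|<s_0(\varepsilon)$, the function $g_i$ is analytic and $|g_i|\le1/N$. Let $T_s$ be the resulting operator for one round. It fixes constants.

For a local function $G$, define

$$
|||G|||=\inf\sum_{\mathsf X}2^{|\mathsf X|}\|G_{\mathsf X}\|_\infty .
$$

The infimum is over finite decompositions $G=\text{const}+\sum G_{\mathsf X}$, where $G_{\mathsf X}$ depends on the rods in a non-empty set $\mathsf X$ of blocks. We claim that

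$$
|||T_sG|||\le\tfrac12|||G|||. \tag{19}
$$

Let $F$ depend on $\mathsf X$. Couple a round started from $\omega$ with a round started from the empty configuration, both at $s=0$. We may generate the whole second copy first, and then the first copy by conditional sampling at each update.

For $\mathsf Y\subset\mathsf X$, let $F^{\mathsf Y}$ be $F$ evaluated on the first output in $\mathsf Y$ and on the second output elsewhere. We extend $F$ by zero to sets of rods with overlaps. Put

$$
\nabla_{\mathsf Y}F=\sum_{\mathsf Y'\subset\mathsf Y}(-1)^{|\mathsf Y\setminus\mathsf Y'|}F^{\mathsf Y'} .
$$

Then

$$
T_sF=\sum_{\mathsf Y,\mathsf I}F_{\mathsf Y,\mathsf I},\qquad F_{\mathsf Y,\mathsf I}(\omega)=\mathbb E\Big[\nabla_{\mathsf Y}F\prod_{i\in\mathsf I}g_i\Big],
$$

where $\mathsf I$ runs over sets of updates that can influence $\mathsf X$. There is an absolute constant $b$ such that:

- at most $b|\mathsf X|$ updates can influence $\mathsf X$;
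- $F_{\mathsf Y,\mathsf I}$ depends on $\omega$ in at most $b(|\mathsf Y|+|\mathsf I|)$ blocks;
- $\mathsf Y$ contains at least $|\mathsf Y|/b$ blocks whose outcomes are independent.

The quantity $\nabla_{\mathsf Y}F$ vanishes unless the copies differ in every block of $\mathsf Y$. Thus Proposition 17 gives

$$
\|F_{\mathsf Y,\mathsf I}\|_\infty\le2^{|\mathsf Y|}N^{-|\mathsf Y|/b-|\mathsf I|}\|F\|_\infty .
$$

The term $F_{\emptyset,\emptyset}$ is constant. With $\beta=2^{b+1}N^{-1/b}$ we obtain

$$
|||T_sF|||\le\big((1+\beta)^{(1+b)|\mathsf X|}-1\big)\|F\|_\infty\le\tfrac12\,2^{|\mathsf X|}\|F\|_\infty ,
$$

which proves (19).

We also have $\|T_sF\|_\infty\le(1+1/N)^{b|\mathsf X|}\|F\|_\infty$, and hence $\|T_sG-G\|_\infty\le2|||G|||$. Therefore $T_s^kF$ converges to a constant, uniformly in $\omega$ and in $|s|<s_0$. The limit is analytic in $s$.

For real $s$, the finite-volume measures at activity $\zeta e^{sf}$ give $F$ and $T_s^kF$ the same expectation whenever $\mathsf X$ is at distance at least $20k\ell$ from the boundary. Take $F$ to be the sum of $f(p)$ over the rods in a unit cube. It follows that the derivative of the pressure in $s$ is the analytic limit just constructed. ∎

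## 6 The structure factor and the Hessian of the functional

We prove Theorem 4 by computing a covariance in a box and transferring it to infinite volume. Write $\omega(G)=\sum_{x\in\omega}G(x)$ and $f_k(r,p)=e^{ik\cdot r}f(p)$. Covariances are conjugate linear in the second argument. Constants may now depend on $f$.

**Step A: A covariance in a box.** Let $Q=[0,1)^3$. Let $\Lambda$ and $\Lambda'$ be concentric cubic regions around $Q$, with sides approximately $\log^{4/3}N$ and half of that, and with $|\Lambda|\le\log^4N$.

Take $a=\zeta e^{-K(c1_{\Lambda^c})}1_\Lambda$. Then $\rho^*=(c+O(\varepsilon))1_\Lambda$, so $a$ is balanced. By (5) and (3), a minimiser $\rho$ satisfies $\|\rho-c1_\Lambda\|\le C\varepsilon|\Lambda|^{1/2}$. Its reference process has $q_1=au_{\omega'_1}$.

Let $G$ be bounded and supported in $Q$. Adding a rod changes $N\int|K(G(au_\omega-c))|$ and $N\int G(au_\omega-c)$ by at most a constant. Hence Lemma 11 and (15) give, under $\mu_a$,

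$$
\mathbb E\|K(G(au_\omega-c))\|^2+\Big|\mathbb E\int G(au_\omega-c)\Big|\le CN^{-0.09}. \tag{20}
$$

Put $Y=\omega(1_{\Lambda'}f_k)$ and $\Psi=N\int Gau_\omega+\omega(K(cG))$. The GNZ equation yields

$$
\operatorname{Cov}\big(\omega(G+K(cG)),Y\big)=N\,\mathbb E\int au_\omega G\bar f_k+\operatorname{Cov}(\Psi,Y).
$$

Now $D_y\Psi=K(G(c-au_\omega))(y)$. Proposition 14 and (20) therefore give $\operatorname{Var}\Psi\le CN^{0.91}$ and $\operatorname{Var}Y\le CN|\Lambda|$. Thus

$$
\frac1N\operatorname{Cov}\big(\omega(G+K(cG)),Y\big)=\int cG\bar f_k+o(1). \tag{21}
$$

**Step B: Infinite volume.** We have $a=\zeta$ away from a boundary layer of width $2$. By (1), the laws of the rods in $\Lambda'$ under $\mu_a$ and under the Gibbs measure differ by less than any power of $\varepsilon$. The first claim of Theorem 4 now follows from (20) and the GNZ equation.

Under the Gibbs measure, define

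$$
\mathcal C(G)=\frac1N\sum_{Q'}\operatorname{Cov}\big(\omega(G),\omega(1_{Q'}f_k)\big),
$$

where the sum is over all unit cubes. By (1) it converges absolutely, and the cubes outside $\Lambda'$ contribute $o(1)$ when $G$ is supported in $Q^+$. Hence (21) gives

$$
\mathcal C(G+K(cG))=\int cG\bar f_k+o(1).
$$

By translation invariance there is an integrable $\phi$ on $\mathbb S^2$ such that $\mathcal C(G)=\int G(r,p)e^{-ik\cdot r}\phi(p)\,dr\,dp$. The variance per unit volume in Theorem 4 equals $\int f\phi\,dp$. Choosing $G=1_Qe^{ik\cdot r}g(p)$, we find

$$
\int\big(g+\hat K(k)(cg)\big)\phi\,dp=\int cgf\,dp+o(1),
$$

uniformly for $g$ in a bounded subset of $L^\infty$.

Assumption 6 implies $U\ge-(1-\gamma)c^{-1}$ as a quadratic form. Since $|\sigma_k|\le1$, we have $c^{-1}+U_k\ge\gamma c^{-1}$. By Lemma 8(b), the function $g=(1+\hat K(k)c)^{-1}f$ is uniformly bounded, and $cg\to(c^{-1}+U_k)^{-1}f$ in $L^2$. This choice of $g$ completes the proof. ∎

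## 7 Sharpness of the threshold

We prove Theorem 1(b). Suppose that (1) holds at activity $z$, with $m=N^{-1/100}$, along a sequence $\varepsilon\to0$. We show that a constant minimises $\Omega_z$, so that $z\le z_I$.

Let $\Lambda$ have side $\lceil N\rceil$, let $a=z1_\Lambda$, and let $w\le a$ be given by Proposition 12 with $\theta=0$. Testing $\mathcal F_a$ with a minimiser of $\Omega_z$ and using (8) gives

$$
\mathbb E\mathcal F_a(w)\le|\Lambda|\,(\min\Omega_z+C\tau). \tag{22}
$$

The function $t\log(t/ez)-t^2/2z$ is convex on $[0,z]$. Jensen's inequality for $A$ and Lemma 8(b) therefore give

$$
\mathcal F_a(w)\ge\int\Omega_z\big(Aw(r,\cdot)\big)\,dr+\frac1{2z}\big(\|w\|^2-\|Aw\|^2\big)-C\varepsilon|\Lambda| .
$$

The first term on the right is at least $|\Lambda|(\min\Omega_z-C/N)$. Hence $\mathbb E(\|w\|^2-\|Aw\|^2)\le C\tau|\Lambda|$.

By (1) the Gibbs measure is unique, so the expectation $c'$ of $zu_\omega(x)$ under it does not depend on $x$. Put $v=w-c'1_\Lambda$. The form $\|v\|^2-\|Av\|^2$ is non-negative, and its value at $1_\Lambda$ is at most $C|\Lambda|/N$. Thus

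$$
\mathbb E\big(\|v\|^2-\|Av\|^2\big)\le C\tau|\Lambda| . \tag{23}
$$

Let $L=N^{1/50}$. We estimate $\langle v,K_0v\rangle$ separately at low and at high frequencies.

**Low frequencies.** By (1), the mean of $zu_\omega(x)-c'$ is $o(1)$, even conditionally on all rods at distance more than $N^{1/100}\log^2N$ from $x$, provided $x$ is at least that far from $\Lambda^c$. This distance is $o(L)$. So the average of $(zu_\omega-c')1_\Lambda$ over balls of radius $L$ in the variable $r$ has expected squared norm $o(|\Lambda|)$. By Jensen's inequality the same is true for its conditional expectation $v$. The frequencies $|k|\le1/L$ therefore contribute $o(|\Lambda|)$ to $\mathbb E\|v\|^2$.

**High frequencies.** For $|k|>1/L$, the set $\{p:|k\cdot p|\le|k|/L\}$ has measure $1/L$. Outside it, $1-\sigma_k^2\ge L^{-4}/C$. Thus

$$
|\langle\hat v,U_k\hat v\rangle|\le\Big(\int|\hat v|\,dp\Big)^2\le\frac2L\int|\hat v|^2dp+CL^4\int(1-\sigma_k^2)|\hat v|^2dp .
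$$

By (23) and $L^4\tau\to0$, these frequencies also contribute $o(|\Lambda|)$.

We conclude that $\mathbb E\langle v,Kv\rangle=o(|\Lambda|)$. In addition, $\mathbb Ew=c'+o(1)$ outside a negligible boundary layer. Expanding the quadratic part of $\mathcal F_a$ and applying Jensen's inequality to its entropy part, we obtain

$$
\mathbb E\mathcal F_a(w)\ge|\Lambda|\,\big(\Omega_z(c')-o(1)\big).
$$

By (22), every limit point of $c'$ minimises $\Omega_z$. ∎

## 8 Conclusion

For sufficiently thin rods, a unique non-degenerate minimiser of the Onsager functional guarantees a unique, analytic and exponentially mixing phase of the true gas. The minimiser gives the limiting density of this phase, and the Hessian gives its limiting structure factor. Without a field, this identifies $z_I$ as the limiting activity up to which the correlation length stays of the order of a rod length.

Our results have two limits. The required aspect ratio depends on the distance to $z_I$, so a window around $z_I$, which shrinks as $\varepsilon\to0$, is not covered. Also, Theorem 1(b) is a lower bound on the correlation length. It does not classify the Gibbs measures above $z_I$ in zero field, where rotations make the Hessian degenerate.

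## Appendix A: Estimates for the excluded volume operator

*Proof of Lemma 8.* Two rods with orientations $p,q$ overlap exactly when the difference of their centres lies in the $\varepsilon$-neighbourhood of the parallelogram $[-\frac12,\frac12]p+[-\frac12,\frac12]q$. By Steiner's formula this set has volume

$$
2\varepsilon|p\times q|+2\pi\varepsilon^2+\tfrac43\pi\varepsilon^3 .
$$

Since $U1=\pi/4$, this proves (a).

The first term is the volume of the slab over the parallelogram. If $\mathbf n$ is its unit normal, the symbol of $K$ therefore has kernel

$$
\hat K(k;p,q)=|p\times q|\,\sigma_k(p)\,\sigma_k(q)\,\frac{\sin(\varepsilon k\cdot\mathbf n)}{\varepsilon k\cdot\mathbf n}+O(\varepsilon),
$$

uniformly in $k,p,q$. The symbol of $K_0$ is $U_k$, and

$$
\|U_k\|_{HS}\le\int\sigma_k^2\,dp\le\frac C{1+|k|}.
$$

As $|1-\sin t/t|\le|t|$, it follows that $\|\hat K(k)-U_k\|_{HS}\le C\varepsilon$. This proves (b).

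The decay of $U_k$ shows that $K_0$ is a norm limit of its smooth truncations in $k$. Each truncation has a continuous kernel which decays rapidly in the difference of the positions, uniformly in $p,q$. By Schur's test, its product with $1-P_n$ tends to zero in norm. Together with (b), this proves (c).

Finally, Plancherel's theorem gives

$$
\|K^21_\Lambda\|_{HS}^2\le C|\Lambda|\int\|\hat K(k)\|_{HS}^4\,dk,\qquad \int\|\hat K(k)\|_{HS}^2\,dk\le CN .
$$

On $|k|\le N$ we have $\|\hat K(k)\|_{HS}\le C/(1+|k|)$, whose fourth power is integrable. On $|k|>N$ we have $\|\hat K(k)\|_{HS}\le C\varepsilon$, so this range contributes at most $C\varepsilon^2N$. This proves (d). ∎

## Appendix B: Regular activities

*Proof of Lemma 7.* If $\zeta=ce^{Uc}$, then

$$
\Omega_\zeta(f)-\Omega_\zeta(c)=\int h(f|c)+\tfrac12\langle f-c,U(f-c)\rangle . \tag{24}
$$

Under $(f,c)\mapsto(sf,sc)$ the first term is multiplied by $s$ and the second by $s^2$.

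(a) If $c$ is a minimiser, this scaling gives

$$
s\int h(f|sc)+\tfrac12\langle f-sc,U(f-sc)\rangle\ge0\qquad\text{for all }f\ge0. \tag{25}
$$

For the activity $sce^{sUc}=sc^{1-s}\zeta^s$, the excess of $f$ over $sc$ is thus at least $(1-s)\int h(f|sc)$. This implies uniqueness and non-degeneracy.

(b) All minimisers of $\Omega_z$ satisfy $f\le z$, and for $z<1$ the functional is strictly convex on this set. Its minimiser is then unique and hence constant, so $c_I>0$. The Hessian in degree two gives $c_I\le1/\lambda_2$. Non-negativity of (24) is a closed condition on the constant $c$, so $c_I$ is attained.

Let $c_1<c_I$ correspond to $z_1$, and choose $\gamma$ with $c_1+\gamma\le(1-\gamma)c_I$. For $c\le c_1$ we have $\bar c=sc_I$ with $s\le1-\gamma$. Assumption 6 follows from (25).

(c) Let $M=\max(1,\max\zeta)$. We first claim that, for some $\gamma_0\in(0,\frac12)$,

$$
\Omega_\zeta(f)-\Omega_\zeta(c)\ge2\gamma_0\int h(f|c)\qquad\text{for }0\le f\le4M. \tag{26}
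$$

Otherwise there are such $f_j$ with $H_j=\int h(f_j|c)>0$ and $\Omega_\zeta(f_j)-\Omega_\zeta(c)=o(H_j)$. They form a minimising sequence, so they converge weakly to $c$. Since $U$ is compact, (24) gives $H_j\to0$, and hence $f_j\to c$ strongly.

By (2), a subsequence of $(f_j-c)/\sqrt{H_j}$ converges weakly to some $v$ with $\int v^2/2c\le1$. By (24), $\frac12\langle v,Uv\rangle=-1$. Thus $v\ne0$ and $\langle v,(c^{-1}+U)v\rangle\le0$, which contradicts regularity.

Now scale (26) by $s=1+\gamma_0$ and use $s(1-2\gamma_0)\le1-\gamma_0$. This gives

$$
(1-\gamma_0)\int h(sc+v|sc)+\tfrac12\langle v,Uv\rangle\ge0\qquad\text{for }-sc\le v\le3M .
$$

For $\gamma=\gamma_0\min(1,\min c)$ we have $\bar c\le sc$. The monotonicity of $h$ then yields Assumption 6. ∎
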